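\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{MT}[equation]{Main Theorem}
\theoremstyle{definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{para}[equation]{}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\ot}{\otimes}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fso}{\mathfrak{so}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\simc}{\mathrm{sc}}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\HSpin}{HSpin}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\trdeg}{trdeg}
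\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The essential $p$-dimension of the exceptional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We finish the computation of the essential $p$-dimension of the simple
algebraic groups of exceptional type over an algebraically closed field of
characteristic zero. For example, the value for $E_8$ is $72$ at the prime $2$
and $22$ at the prime $3$. We also show that the simply connected group of type
$E_7$ has essential dimension $11$. In each case the answer is read off from
the center of a subgroup of maximal rank.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{essential dimension} $\ed(G)$ of an algebraic group $G$ is the number
of independent parameters needed to define an arbitrary $G$-torsor. If one may
first extend the field by a degree prime to $p$, one obtains the
\emph{essential $p$-dimension} $\ed_p(G)$. Computing these numbers for simple
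groups is one of the basic problems of the subject, see the surveys \cite{Re}
and \cite{Mer}.

For exceptional groups, five values of $\ed_p$ have remained unknown: those of
$E_6^\ad$ at $3$, of $E_7^\simc$ and $E_7^\ad$ at $2$, and of $E_8$ at $2$ and
at $3$. Reichstein and Youssin \cite{RY} obtained lower bounds from finite
abelian subgroups. Ofek \cite{Of} raised several of them substantially by
comparing $G$ with the centralizer of such a subgroup. Upper bounds are
in \cite{Mac} and \cite{Mer}. This paper determines all five values
(Th.~\ref{main}).

The plan resembles that of Garibaldi and Qu\'eguiner-Mathieu \cite{GQ}. To compute
the Rost invariant of torsors coming from the center, they make a field
extension that loses no information, locate the center inside a product of
groups of type $A$, and find the answer there in terms of the Tits class. We also
use a center, to bound essential dimension. The center of $G$ is too small for this, so we
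use the center of a subgroup $H$ of maximal rank. Twisting by torsors from that
center shows that $\ed_p(G)\ge\ed_p(H)$. The Tits algebras of $H$ then bound
$\ed_p(H)$ from below, by a theorem of Karpenko and Merkurjev \cite{KM}.

The inequality $\ed_p(G)\ge \ed_p(H)$ for centralizers is due to Ofek; we prove
the version that we need in \S\ref{cent.sec}. For upper bounds we use the Cartan
subspaces of Vinberg \cite{Vi}. What is new here is the choice of the subgroups
$H$ and the proof that the resulting bounds are attained.

\section{Statement of results} \label{results.sec}

We fix an algebraically closed field $k$ \emph{of characteristic zero}. All
groups are linear algebraic groups over $k$, and all fields contain $k$. We
write $\G_K$ for the absolute Galois group of $K$.

For $\xi\in H^1(K,G)$, let $\ed(\xi)$ be the least transcendence degree over $k$
of a subfield of $K$ to which $\xi$ descends. Let $\ed_p(\xi)$ be the least
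value of $\ed(\xi_{K'})$ for $K'/K$ finite of degree prime to $p$. The maxima
over all $K$ and $\xi$ are $\ed(G)$ and $\ed_p(G)$. Suppose that $R$ is a
\emph{generically free} representation of $G$, i.e., that the points of a dense
open subset have trivial stabilizer. Then
\begin{equation} \label{genfree}
\ed_p(G)\le\ed(G)\le\dim R-\dim G,
\end{equation}
and $\ed_p(G)$ is attained by the generic torsor, which is defined over
$k(R)^G$; see \cite{Re} or \cite{Mer}.

We use the following case of the theorem of Karpenko and Merkurjev, see
\cite{KM} and \cite[Th.~4.1]{Re}. Let $A\cong(\Z/p\Z)^r$ be a central subgroup
of a group $H$. If $p^e$ divides the dimension of every representation of $H$ on
which $A$ acts through a nontrivial character, then
\begin{equation} \label{KM}
\ed_p(H)\ge rp^e-\dim H.
\end{equation}
(The hypothesis says that, for a generic $H/A$-torsor over $K$, the Tits
algebras attached to its class in $H^2(K,A)$ and to nontrivial characters of $A$
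have index divisible by $p^e$.) For an exceptional simple group, the right side
of \eqref{KM} is negative. The next result lets us apply it to a subgroup
instead.

\begin{prop}[cf.~\cite{Of}] \label{cent.prop}
Let $G$ be connected and semisimple, and let $B$ be a finite abelian
$p$-subgroup of $G$ whose centralizer is finite. For every elementary abelian
subgroup $A$ of $B$, we have $\ed_p(G)\ge\ed_p(C_G(A))$.
\end{prop}

Our result is the following.

\begin{MT} \label{main}
We have
\begin{gather*}
\ed_3(E_6^\ad)=12,\qquad \ed_2(E_7^\simc)=11,\qquad \ed_2(E_7^\ad)=27,\\
\ed_2(E_8)=72,\qquad \ed_3(E_8)=22.
\end{gather*}
Moreover, $\ed_2(\HSpin_{16})=72$ and $\ed(E_7^\simc)=11$.
\end{MT}

Types $E_6$, $E_8$, and $E_7$ are treated in sections \ref{E6.sec},
\ref{E8.sec}, and \ref{E7.sec}. The half-spin group is treated along with $E_8$,
and the last equality in \S\ref{app.sec}. The table below lists the subgroups $H$
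and the best earlier bounds known to us.\footnote{The earlier bounds, from
\cite{RY}, \cite{Of}, \cite{Mac}, and \cite{Mer}, are quoted from memory and
only for comparison. No proof depends on them.}
\[
\begin{array}{cc|c|cc}
G&p&\text{earlier range}&H^\circ&rp^e-\dim H\\ \hline
E_6^\ad&3&6\text{--}21&\text{torus}&2\cdot9-6\\
E_7^\simc&2&7\text{--}11&A_1^7&4\cdot8-21\\
E_7^\ad&2&19\text{--}57&A_1^7&3\cdot16-21\\
E_8&2&60\text{--}120&D_4^2&2\cdot64-56\\
E_8&3&13\text{--}73&A_2^4&2\cdot27-32
\end{array}
\]

\begin{rmk}
(i) The values of $\ed_p$ for all other exceptional simple groups and primes were
already known, see \cite{Ga} and \cite{Mac}. So the theorem completes the list
in characteristic zero.

(ii) We do not determine the ordinary essential dimension of $E_6^\ad$,
$E_7^\ad$, or $E_8$. For these, the theorem gives the lower bounds $12$, $27$,
and $72$.

(iii) For $A_1^7$ and $A_2^4$, the exponent $e$ is the minimum weight of a
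linear code. The use of codes in this setting goes back to Cernele and
Reichstein \cite{CR}.
\end{rmk}

\section{Restricting to a centralizer} \label{cent.sec}

In this section we prove Prop.~\ref{cent.prop}. Put $H=C_G(A)$; it contains $B$.
Fix a generically free representation $R$ of $H$, put $F=k(R)^H$, and let
$\xi\in H^1(F,H)$ be the generic torsor.

By \cite[Th.~1.1]{CGR}, every linear algebraic group over $k$ has a finite
subgroup to which all of its torsors over fields reduce. We may therefore
represent torsors by homomorphisms with finite image. Let $c\colon\G_F\to H(k)$
represent $\xi$.

\begin{lem} \label{irred}
Let $F'/F$ be finite of degree prime to $p$. No proper parabolic subgroup $Q$ of
$G_{\bar F}$ contains $A$ and satisfies $c(\gamma)\,\gamma(Q)\,c(\gamma)^{-1}=Q$
for all $\gamma\in\G_{F'}$.
\end{lem}

\begin{proof}
This is the fixed point method of \cite{RY}. Let $Y$ be the projective
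$H$-variety of proper parabolic subgroups containing $A$. A subgroup $Q$ as in
the statement is an $F'$-point of the twist of $Y$ by $\xi$. That twist then has
a point over an extension $F''$ of $k(R)^B$ of degree prime to $p$. Over
$k(R)^B$, the torsor $\xi$ is induced from the Galois extension $k(R)$. We obtain
a $B$-equivariant morphism $\operatorname{Spec}E\to Y$, where $E$ is the field
$k(R)\ot_{k(R)^B}F''$.

Choose coordinates on $R$ that are eigenvectors for $B$. The lexicographic
valuation on $k(R)$ is $B$-invariant and has residue field $k$. The ramification
indices of its extensions to $E$ add up to $[E:k(R)]$, which is prime to $p$, so
the $p$-group $B$ fixes one of these extensions. Its center on $Y$ is a $k$-point
fixed by $B$. Thus $B$ lies in a proper parabolic subgroup of $G$, hence in one of
its Levi subgroups. Then $B$ centralizes a nontrivial torus, contrary to
hypothesis.
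\end{proof}

\begin{para}[Valuations] \label{val}
We recall two facts from \cite{EP}. Let $K$ carry a valuation that is trivial on
$k$, with residue field $K_v$ and value group isomorphic to $\Z^s$ as a group.
First,
\begin{equation} \label{abh}
\trdeg_k K_v+s\le\trdeg_k K.
\end{equation}
Second, extend the valuation to $\bar K$ and let $I\subset D\subset\G_K$ be the
inertia and decomposition groups. Take $s$ elements of $K$ whose values form a
basis. Their Kummer characters give a map $D\to\widehat\Z^s$ that is bijective on
$I$. Hence $D\cong I\times\G_{K_v}$ with $I\cong\widehat\Z^s$; in particular, $I$
is central in $D$.
\end{para}

\begin{proof}[Proof of Prop.~\ref{cent.prop}]
Identify $A$ with $\mu_p^r$ and put $K=F(t_1,\dots,t_r)$. Let
$\kappa\colon\G_K\to A$ be the Kummer character of $(t_1,\dots,t_r)$. As $A$ is
central in $H$, the product $\rho=c\kappa$ is a homomorphism $\G_K\to H(k)$. We
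view it as a $G$-torsor.

There is an extension $K'/K$ of degree prime to $p$ over which this torsor
descends to a subfield $K_0$ with $\trdeg_kK_0\le\ed_p(G)$. That is, there are
$\rho_0\colon\G_{K_0}\to G(k)$ and $g\in G(\bar K)$ with
\begin{equation} \label{cobound}
\rho(\gamma)\,\gamma(g)=g\,\rho_0(\gamma)\qquad(\gamma\in\G_{K'}).
\end{equation}
Give $K$ the lexicographic valuation in the $t_i$, with residue field $F$. Extend
it to $K'$ so that the ramification index and the degree of the residue field
$F'$ are both prime to $p$. Extend it further to $\bar K$, with valuation ring
$\cO$. Write $I\subset D$ and $I_0\subset D_0$ for the inertia and decomposition
groups of $K'$ and $K_0$. We have $c(I)=1$. The values of the $t_i$ remain
independent modulo $p$ in the value group of $K'$, so $\rho(I)=\kappa(I)=A$.

We claim that $g$ belongs to $G(\cO)$. Let $x$ be the reduction of $g$ in the
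wonderful compactification \cite{DP} of the adjoint group of $G$. The map from
$G$ to its adjoint group is finite, so if the claim fails, then $x$ is a boundary
point. Its $G\times G$-orbit maps equivariantly to $G/P\times G/P^-$ for some
proper parabolic subgroup $P$. Let $Q$ be the parabolic subgroup of $G_{\bar F}$
given by the image of $x$ in $G/P$. By \eqref{cobound},
$\rho(\gamma)\gamma(Q)\rho(\gamma)^{-1}=Q$ for $\gamma\in D$. Taking $\gamma\in I$
shows that $Q$ contains $A$. We may then replace $\rho$ by $c$ in this equation,
which contradicts Lemma~\ref{irred}. The claim is proved.

The reduction $\bar g\in G(\bar F)$ satisfies \eqref{cobound} for $\gamma\in D$.
In particular, $\rho|_I$ and $\rho_0|_I$ are conjugate over $\bar F$, hence over
$k$. After conjugating $\rho_0$ we may assume that they are equal, and then
$\bar g$ lies in $H(\bar F)$.

Put $A_0=\rho_0(I_0)$. This group contains $A$ and is central in $\rho_0(D_0)$,
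so $\rho_0(D_0)$ is contained in $H$. Let $F_0$ be the residue field of $K_0$. The
value group of $K_0$ is a subgroup of that of $K'$, so it is free of some rank
$s$. By \ref{val}, the abelian group $A_0$ is generated by $s$ elements.

Restrict everything to a complement $\G_{F'}$ of $I$ in $D$. The element $\bar g$
shows that $c$ and $\rho_0\kappa^{-1}$ define the same class in $H^1(F',H)$. Since
$D_0\cong I_0\times\G_{F_0}$, we have $\rho_0\kappa^{-1}=c_0\kappa_0$. Here $c_0$
is a homomorphism defined on $\G_{F_0}$ whose image centralizes $A_0$, and
$\kappa_0\colon\G_{F'}\to A_0$ is a homomorphism. By Kummer theory, $\kappa_0$ is
given by $s$ elements $u_1,\dots,u_s$ of $F'$. Therefore $\xi_{F'}$ descends to
$F_0(u_1,\dots,u_s)$, and \eqref{abh} gives
\[
\ed_p(H)=\ed_p(\xi)\le\trdeg_kF_0+s\le\trdeg_kK_0\le\ed_p(G).\qedhere
\]
\end{proof}

\section{The center of a subgroup and the torus} \label{torus.sec}

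From now on, $(G,p)$ is one of the pairs in the main theorem. Let $T$ be a maximal
torus of $G$, with character lattice $X$ and Weyl group $W$. Call $w\in W$
\emph{elliptic} if it has order $p$ and fixes no nonzero element of $X$. Then
$1+w+\dots+w^{p-1}=0$, so the fixed subgroup $T^w$ is killed by $p$. For $p=2$, the
element $w=-1$ belongs to $W$, and $T^w$ is the $2$-torsion of $T$.

\begin{prop} \label{lower}
Let $w$ be elliptic and let $A$ be a subgroup of $T^w$ of rank $r$. Suppose that
$p^e$ divides the dimension of every representation of $C_G(A)$ on which $A$ acts
through a nontrivial character. Then
\[
\ed_p(G)\ge rp^e-\dim C_G(A).
\]
\end{prop}

\begin{proof}
Let $n\in N_G(T)$ represent $w$. As $n^p$ lies in $T^w$, the group $B$ generated
by $T^w$ and $n$ is a finite abelian $p$-group.

Give the roots squared length $2$. Nonzero elements of $X$ then have squared length
at least $3/2$, and $1-w$ multiplies squared lengths by $4$ if $p=2$ and by $3$ if
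$p=3$. So no root lies in $(1-w)X$, i.e., no root is trivial on $T^w$. The fixed
space of $T^w$ in $\Lie G$ is therefore $\Lie T$, on which $n$ has no nonzero fixed
vector. Hence $C_G(B)$ is finite. Now combine Prop.~\ref{cent.prop} with
\eqref{KM}.
\end{proof}

\begin{para}[Dimensions of representations] \label{dims}
Consider a representation of $SL_2$, $SL_3$, or $\Spin_8$ on which the center acts
through a nontrivial character. Its dimension is divisible by $2$, $3$, or $8$
respectively. Indeed, zero is not a weight, and the Weyl orbit of a nonzero weight
has size divisible by that number. (For $\Spin_8$, the Weyl group has order $192$,
and its maximal parabolic subgroups have order $24$ or $8$.)
\end{para}

\section{Reduction to a smaller structure group} \label{red.sec}

We say that a group $H$ \emph{reduces at $p$} to a subgroup $H'$ if every
$H$-torsor over a field comes from an $H'$-torsor after an extension of degree
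prime to $p$. This relation is transitive, and it implies $\ed_p(H)\le\ed_p(H')$.

\begin{para} \label{index}
If $H'$ has finite index prime to $p$, then $H$ reduces at $p$ to $H'$, because
every twist of $H/H'$ has a closed point of degree prime to $p$. Every $G$-torsor
comes from $N_G(T)$, since twisted forms of $G$ have maximal tori. It follows that
$G$ reduces at $p$ to every subgroup $H\supset T$ such that $N_H(T)/T$ has index
prime to $p$ in $W$.
\end{para}

\begin{para} \label{kac}
We use the classification of inner automorphisms of finite order
\cite[Ch.~8]{Kac}. In each of the following cases, the order of $\theta$ and the
dimension of its centralizer determine the subgroup generated by $\theta$ in the
adjoint group, up to conjugacy. The last column is the index in $W$ of the Weyl
group of the connected centralizer.
\[
\begin{array}{c|cccc}
&\text{order}&\text{dimension}&\text{type}&\text{index}\\ \hline
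E_6&3&24&A_2^3&240\\
E_7&2&69&D_6A_1&63\\
E_8&2&120&D_8&135\\
E_8&2&136&E_7A_1&120\\
E_8&3&86&E_6A_2&2240
\end{array}
\]
We also use Steinberg's theorem \cite{St} that a semisimple element of a simply
connected group has connected centralizer.
\end{para}

Fix a primitive $p$th root of unity $\zeta$ and put $\g=\Lie G$. The next lemma is
a special case of the theory in \cite{Vi}.

\begin{lem} \label{vinberg}
Let $\theta\in G$ have order $p$ and normalize a torus $S$. Suppose that $\theta$
fixes no nonzero vector of $\Lie S$, and that $\g^S=\Lie S\oplus\fm$ for a
semisimple subalgebra $\fm$ fixed pointwise by $\theta$. Put $H=C_G(\theta)$ and
$N=N_H(S)$, and let $\g_1$ be the $\zeta$-eigenspace of $\theta$ in $\g$. Then
there is an $H$-equivariant morphism from a dense open subset of $\g_1$ to $H/N$.
In particular, every $H$-torsor comes from an $N$-torsor.
\end{lem}

\begin{proof}
Put $\fc=\g_1\cap\Lie S=\g_1\cap\g^S$. No nonzero character of $S$ has
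differential vanishing on $\fc$. For $p=2$ this is clear. For $p=3$, such a
character would be a rational eigenvector of $\theta$ with eigenvalue
$\zeta^{\pm1}$. So the set $\fc'$ of elements of $\fc$ with centralizer $\g^S$ is
open and dense in $\fc$.

Consider the map $H\times^N\fc'\to\g_1$. For $x\in\fc'$, the operator $\ad\,x$ is
bijective on the sum of the nonzero weight spaces of $S$, and it shifts the
eigenspaces of $\theta$. Hence $\g_1=\fc+[\Lie H,x]$, and the map is smooth. If
$h\in H$ carries one element of $\fc'$ to another, then it preserves $\g^S$ and
its center $\Lie S$, so $h\in N$. Thus the map is also injective, and it is an open
immersion. This proves the first claim.

The twist of $\g_1$ by an $H$-torsor is a vector space over an infinite field. So
the twist of the open subset has a rational point, and so does the twist of $H/N$.
\end{proof}

When $S$ is a maximal torus, the group $N$ is finite and we get a bound at once.

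\begin{lem} \label{finite}
Let $\theta\in N_G(T)$ have order $p$ and represent an elliptic element $w$. Let
$a\in T$ have order $p$, with $W$-orbit of size prime to $p$. If the set $\Psi$ of
roots $\alpha$ with $\alpha(a)=\zeta$ generates $X$, then
\[
\ed_p(C_G(\theta))\le\frac{\dim T}{p-1}+\frac{|\Psi|}{p}.
\]
\end{lem}

\begin{proof}
Apply Lemma~\ref{vinberg} with $S=T$. The group $N$ is finite because
$N\cap T=T^w$. So $C_G(\theta)$ reduces at $p$ to a Sylow $p$-subgroup $P$ of $N$,
and $P$ contains the central element $\theta$. After replacing $a$ by a
$W$-conjugate, we may assume that $P$ centralizes $a$.

Let $U$ be the $\zeta$-eigenspace of $a$ in $\g_1$. Since $\theta$ permutes the root
spaces indexed by $\Psi$ freely, $U$ has dimension $|\Psi|/p$, and the weights of
$T^w$ on $U$ are the restrictions of the elements of $\Psi$. The space $\fc$ has
dimension $(\dim T)/(p-1)$.

An element of $P$ that is trivial on $\fc$ is trivial on $X$, because characters
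are determined by their restrictions to $\fc$. It therefore lies in $T^w$. If it is
also trivial on $U$, then it is killed by $\Psi$ and equals $1$. So $\fc\oplus U$ is
a faithful representation of the finite group $P$, and \eqref{genfree} applies.
\end{proof}

\section{Type $E_6$} \label{E6.sec}

Let $G=E_6^\ad$ and $p=3$. There is a homomorphism $SL_3^3\to G$ under which
\[
\fe_6=\fsl_3^3\oplus(V_1\ot V_2\ot V_3)\oplus(V_1\ot V_2\ot V_3)^*,
\]
where $V_i$ is the standard representation of the $i$th factor. Its kernel consists
of the triples of scalars with product $1$. Let $T$ be the image of the diagonal
torus. Put $d=\diag(1,\zeta,\zeta^2)$, let $\sigma\in SL_3$ be a cyclic permutation
matrix, and define elements of $G$ by
\[
a=(\zeta,1,1),\qquad b=(d,d,d),\qquad\theta=(\sigma,\sigma,\sigma).
\]
The class $w\in W$ of $\theta$ is elliptic. Let $s\in W$ be the class of
$(\sigma,\sigma^{-1},1)$. The cyclic permutation $\tau$ of the three factors
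preserves the root system. It belongs to $W$ because it has odd order. As $\sigma$
conjugates $d$ to $\zeta^{\pm1}d$, each of $w$, $s$, and $\tau$ fixes $a$ and $b$.

\begin{para}[The lower bound]
Let $A\subset T^w$ be generated by $a$ and $b$; it has rank $2$. The roots of
$\fsl_3^3$ are nontrivial on $b$, and the other roots are nontrivial on $a$. Hence
$C_G(A)$ has dimension $6$.

Let $\pi$ be the $3$-group generated by $s$ and $\tau$. Its inverse image in
$N_G(T)$ lies in $C_G(A)$. The commutator of $s$ and $\tau$ is $w^{\pm1}$, so every
subgroup of $\pi$ of index at most $3$ contains $w$. Thus the $\pi$-orbit of every
nonzero element of $X$ has size divisible by $9$. A representation of $C_G(A)$ on
which $A$ acts through a nontrivial character has no zero weight, so its dimension
is divisible by $9$. Proposition~\ref{lower} gives $\ed_3(G)\ge18-6=12$.
\end{para}

\begin{para}[The upper bound] \label{E6.upper}
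The element $\theta$ permutes the $72$ root spaces freely, so its centralizer has
dimension $24$. By \ref{kac}, it is conjugate to $a^{\pm1}$. The stabilizer of $a$
in $W$ contains $S_3^3$ and $\tau$, so its index divides $80$. By \ref{index}, $G$
reduces at $3$ to $C_G(\theta)$.

The roots taking the value $\zeta$ on $a$ are the $27$ weights of
$V_1\ot V_2\ot V_3$. They generate $X$, because $T$ acts faithfully on that space.
Lemma~\ref{finite} gives $\ed_3(G)\le3+9=12$.

We note for later use that, by Lemma~\ref{vinberg}, a general element of
$V_1\ot V_2\ot V_3$ has finite stabilizer in $SL_3^3$.
\end{para}

\section{Type $E_8$} \label{E8.sec}

Let $G$ be the group of type $E_8$.

\begin{para}[The prime $2$] \label{E8.two}
There is a homomorphism $\Spin_8\times\Spin_8\to G$ under which
\begin{equation} \label{D4D4}
\fe_8=\fso_8\oplus\fso_8\oplus\bigoplus\nolimits_{i=1}^3V_i\ot V_i',
\end{equation}
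where the $V_i$ and $V_i'$ are the $8$-dimensional irreducible representations of
the two factors. Let $A$ be the center of the image. It is a subgroup of rank $2$
of the $2$-torsion of a maximal torus, and its nontrivial characters are those of
the summands $V_i\ot V'_i$. Hence $C_G(A)$ has dimension $56$.

Each of these characters is nontrivial on the centers of both factors. By
\ref{dims}, the corresponding representations have dimension divisible by $64$.
Proposition~\ref{lower} gives $\ed_2(G)\ge128-56=72$. The centralizer of a
nontrivial element $a\in A$ is $\HSpin_{16}$. It contains the image of
$\Spin_8\times\Spin_8$, and the same argument gives $\ed_2(\HSpin_{16})\ge72$.

Now let $\theta\in G$ be a Chevalley involution; it represents $-1\in W$. Its
centralizer has dimension $120$, so it is conjugate to $a$, and $G$ reduces at $2$
to $C_G(\theta)\cong\HSpin_{16}$ by \ref{index} and \ref{kac}. The $W$-orbit of $a$
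has $135$ elements. The roots taking the value $-1$ on $a$ are the $128$ half-spin
weights, which generate $X$. By Lemma~\ref{finite},
\[
\ed_2(G)\le\ed_2(\HSpin_{16})\le8+64=72.
\]
\end{para}

\begin{para}[The lower bound at $3$]
Let $L\subset G$ be a subgroup of type $A_2^4$, the image of $SL_3^4$, and let $A$
be its center. The character group of $A$ is a subgroup of $(\Z/3\Z)^4$. With
suitable labeling it is the tetracode \cite{CS}, generated by
\begin{equation} \label{tetra}
(1,1,1,0)\quad\text{and}\quad(1,-1,0,1).
\end{equation}
Each of its eight nonzero words has three nonzero entries, and $\fe_8$ is the sum
of $\fsl_3^4$ and the eight corresponding representations of dimension $27$. Hence
$C_G(A)$ has dimension $32$.

The product of Coxeter elements of the four factors is elliptic and fixes $A$. By
\ref{dims}, we may take $p^e=27$ in Prop.~\ref{lower}, and we get
$\ed_3(G)\ge54-32=22$.
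\end{para}

The reverse inequality follows from \eqref{genfree} and the next two lemmas.

\begin{lem}
The group $G$ reduces at $3$ to $L$.
\end{lem}

\begin{proof}
Consider the subgroup $E\cdot M=(E\times M)/\mu_3$ of $G$, where $E=E_6^\simc$,
$M=SL_3$, and $\mu_3$ is embedded diagonally. It is the centralizer of a generator
$z$ of the center of $M$, and
\[
\fe_8=\fe_6\oplus\fsl_3\oplus(\mathbf{27}\ot\mathbf3)\oplus(\mathbf{27}\ot\mathbf3)^*.
\]
Let $\theta\in E$ be the image of $(\sigma,\sigma,\sigma)$ and let $S\subset E$ be
the image of the diagonal torus, as in \S\ref{E6.sec}. The representation
$\mathbf{27}$ has no zero weight, and $\theta$ permutes its weights freely. So
Lemma~\ref{vinberg} applies with $\fm=\Lie M$, and $C_G(\theta)$ has dimension
$24+8+54=86$.

By \ref{index} and \ref{kac}, $G$ reduces at $3$ to $C_G(\theta)$, and hence to the
group $N$ of Lemma~\ref{vinberg}. This group normalizes $M$, so a subgroup of index
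at most $2$ centralizes $z$. Thus $G$ reduces at $3$ to the centralizer of $\theta$
in $E\cdot M$. Since $E$ embeds in $E\cdot M$, that centralizer is
$C_E(\theta)\cdot M$. It is connected of type $A_2^4$, and all such subgroups of
$G$ are conjugate \cite{Dy}.
\end{proof}

\begin{lem}
The group $L$ acts generically freely on the $54$-dimensional space
\[
(V_1\ot V_2\ot V_3)\oplus(V_1\ot V_2^*\ot V_4),
\]
where $V_i$ is the standard representation of the $i$th copy of $SL_3$.
\end{lem}

\begin{proof}
Let $(g_1,\dots,g_4)\in SL_3^4$ fix a general vector $(x,y)$. By \ref{E6.upper},
the triple $(g_1,g_2,g_3)$ lies in a finite group that depends only on $x$. The
vector $y$ embeds $V_4^*$ as a general $3$-dimensional subspace of $V_1\ot V_2^*$.
An element of that finite group preserving this subspace acts on $V_1\ot V_2^*$ by
a scalar. So $g_1$ and $g_2$ are scalars. As $x$ and $y$ are injective on $V_3^*$
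and $V_4^*$, so are $g_3$ and $g_4$.

The image of $(g_1,\dots,g_4)$ therefore lies in $A$. It is killed by the two
generators \eqref{tetra}, so it is trivial.
\end{proof}

This completes the proof of the main theorem for $E_8$ and $\HSpin_{16}$.

\section{Type $E_7$} \label{E7.sec}

In this section, $G$ has type $E_7$ and $p=2$.

\begin{para}[The lower bounds] \label{E7.lower}
Seven mutually orthogonal roots define a homomorphism $SL_2^7\to G$. Let $A$ be the
center of the image. Its character group is the quotient of $X$ by the span of these
roots, and is a subgroup of $(\Z/2\Z)^7$. For simply connected $G$ it is the Hamming
code, of dimension $4$ and minimum weight $3$. For adjoint $G$ it is the even
subcode, of dimension $3$ and minimum weight $4$; see \cite{CS}.

The only roots in the span are the seven given ones and their negatives, so
$C_G(A)$ has dimension $21$. By \ref{dims} and Prop.~\ref{lower},
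\[
\ed_2(E_7^\simc)\ge4\cdot8-21=11,\qquad\ed_2(E_7^\ad)\ge3\cdot16-21=27.
\]
\end{para}

\begin{para}[A semisimple subgroup] \label{Ldef}
For the upper bounds we use the image $L$ of a homomorphism
$\Spin_8\times SL_2^3\to G$; it has dimension $37$. (The factor of type $A_1^3$ is
the subgroup $G'$ of \cite{GQ}.) Write $U_1,U_2,U_3$ for the standard
representations of the copies of $SL_2$, and $V_1,V_2,V_3$ for the $8$-dimensional
representations of $\Spin_8$. Omitting tensor signs, we have
\begin{align}
\fe_7&=\fso_8\oplus\fsl_2^3\oplus V_1U_2U_3\oplus V_2U_1U_3\oplus V_3U_1U_2,
\label{e7}\\
\mathbf{56}&=V_1U_1\oplus V_2U_2\oplus V_3U_3\oplus U_1U_2U_3.\label{56}
\end{align}
By \eqref{e7}, $\Spin_8$ maps isomorphically onto its image $D$.

Let $S$ be the standard maximal torus of $\Spin_8$. Let $\theta\in\Spin_8$ be a lift
of $\diag(1,-1,\dots,1,-1)\in SO(V_1)$. It has order $2$ and inverts $S$. So it fixes
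a subspace of dimension $12$ in $\fso_8$ and of dimension $4$ in each $V_i$.
\end{para}

\begin{lem} \label{E7.red}
The group $G$ reduces at $2$ to $L$.
\end{lem}

\begin{proof}
Since $L$ contains the center of $G$, we may assume that $G$ is adjoint. By
\eqref{e7}, $C_G(\theta)$ has dimension $12+9+48=69$, and Lemma~\ref{vinberg} applies
with $\fm=\fsl_2^3$. Using \ref{index} and \ref{kac}, we see that $G$ reduces at $2$
to the group $N$ of that lemma. Now $N$ normalizes $\fm$ and its centralizer
$\fso_8$, so it permutes the three nontrivial central elements of $D$. One of them,
say $z$, has an orbit of odd size. Hence $G$ reduces at $2$ to $C_G(\theta,z)$. We
show that this group is conjugate to $L$.

We may assume that $z$ acts trivially on $V_1$. Its connected centralizer has type
$D_6A_1$. This subgroup is its own normalizer, because the stabilizer in $W$ of a
pair of opposite roots is $W(D_6)\times W(A_1)$. So
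\[
C_G(z)=(\Spin_{12}\times SL_2)/\mu,
\]
where $\mu$ is the kernel of $\Sigma\ot U_1$ for a half-spin representation
$\Sigma$. The vector representation of $\Spin_{12}$ is $V_1\oplus U_2U_3$, and on it
$\theta$ has the eigenvalue $-1$ with multiplicity $4$.

Suppose that the image of $(x,u)$ centralizes $\theta$. Then
$x\theta x^{-1}=\theta m$, where $m\in\Spin_{12}$ is central and acts trivially on
$\Sigma$. If $m\ne1$, then $m$ acts as $-1$ on the vector representation, which the
multiplicities forbid. Therefore $C_G(\theta,z)$ is the image of
$C_{\Spin_{12}}(\theta)\times SL_2$, and it is connected.

Let $z'\neq z$ be another nontrivial central element of $D$. It has the eigenvalue
$-1$ with multiplicity $8$ on the vector representation, so $\theta$ and $z'$ are
conjugate in $PSO_{12}$. Their connected centralizers in $C_G(z)$ are thus conjugate,
and that of $z'$ is $L$.
\end{proof}

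\begin{para}[Triality] \label{triality}
Identify each $V_i$ with the octonions. Then $\Spin_8$ is the group of triples of
proper isometries preserving the form $t(x_1,x_2,x_3)=\operatorname{tr}(x_1x_2x_3)$.
Its center consists of the triples of signs with product $1$; see
\cite[\S35]{KMRT}. The form $t$ gives three equivariant products
$V_i\times V_{i+1}\to V_{i+2}$, namely $(x,y)\mapsto\overline{xy}$.

\emph{An element of $\Spin_8$ is trivial if it fixes pointwise general subspaces of
$V_1,V_2,V_3$ of dimensions $(2,2,2)$, or of dimensions $(4,4,0)$.} It is enough to
check that such subspaces generate all three $V_i$ under the products. This is an
open condition, so one example of each kind suffices. Let $i,j,\ell$ generate the
octonions. Take $\langle1,i\rangle$, $\langle1,j\rangle$, $\langle1,\ell\rangle$ in
the first case, and $\langle1,i,j,\ell\rangle$ twice in the second. In both cases the
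three generated subspaces contain $1$. Multiplying by $1$ shows that they are equal
and stable under conjugation. So they form a subalgebra containing $i$, $j$, and
$\ell$.
\end{para}

\begin{lem} \label{sc.free}
If $G$ is simply connected, then $L$ acts generically freely on the
$48$-dimensional space $R=V_1U_1\oplus V_2U_2\oplus V_3U_3$.
\end{lem}

\begin{proof}
View a general vector as a triple of injections $\varphi_i\colon U_i\to V_i$, and
suppose that $(g,u_1,u_2,u_3)$ fixes it. Then $u_i\in SL_2$ preserves the
nondegenerate quadratic form pulled back from $V_i$. So it is
$\diag(\lambda_i,\lambda_i^{-1})$ in a basis of isotropic vectors. Since isotropic
vectors span $V_i$, the eight coordinates of the pullback of $t$ in these bases are
nonzero for general $\varphi_i$. This pullback is preserved too, so
$\lambda_1^{\pm1}\lambda_2^{\pm1}\lambda_3^{\pm1}=1$ for all choices of signs.

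Thus the $u_i$ are signs with product $1$. By \ref{triality}, $g$ is the central
element of $\Spin_8$ with the same signs. So $(g,u_1,u_2,u_3)$ acts trivially on
\eqref{56}, which is a faithful representation of $G$.
\end{proof}

\begin{lem} \label{ad.free}
If $G$ is adjoint, then $L$ acts generically freely on the $64$-dimensional space
$V_1U_2U_3\oplus V_2U_1U_3$.
\end{lem}

\begin{proof}
View a general vector as a pair of injections $\varphi\colon U_2U_3\to V_1$ and
$\psi\colon U_1U_3\to V_2$, and suppose that $(g,u_1,u_2,u_3)$ fixes it. The
quadratic forms on $V_1$ and $V_2$ pull back to a general pair of quadratic forms.
Since
\[
S^2(U_iU_3)=k\oplus(S^2U_i\ot S^2U_3),
\]
we obtain a general pair of linear maps $f_i\colon S^2U_3\to S^2U_i$ with
$u_if_i=f_iu_3$, for $i=1,2$. The image of $u_3$ in $SO(S^2U_3)=SO_3$ commutes with
the two general self-adjoint operators $f_i^*f_i$, so it is trivial. As the $f_i$
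are invertible, all three $u_i$ are $\pm1$.

Consequently $g$ acts by signs on the images of $\varphi$ and $\psi$, and it is
central by \ref{triality}. The element $(g,u_1,u_2,u_3)$ then acts on the last three
summands of \eqref{e7} by signs with product $1$. Two of these signs are $1$, so it
acts trivially on $\fe_7$.
\end{proof}

Lemmas \ref{E7.red}, \ref{sc.free}, and \ref{ad.free}, together with
\eqref{genfree}, give
\[
\ed_2(E_7^\simc)\le48-37=11,\qquad\ed_2(E_7^\ad)\le64-37=27.
\]
These agree with the lower bounds in \ref{E7.lower}.

\section{Application to the essential dimension of $E_7$} \label{app.sec}

For simply connected $E_7$, the extensions of odd degree can be avoided. The upper
bound in the next statement is known, see \cite{Mer}. We include a proof because it
now takes only a few lines.

\begin{cor}
The simply connected group $G$ of type $E_7$ has essential dimension $11$.
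\end{cor}

\begin{proof}
By \ref{E7.lower}, $\ed(G)\ge\ed_2(G)\ge11$.

For the reverse inequality, place $S$ and $\theta$ from \ref{Ldef} in the second
factor of $\Spin_8\times\Spin_8\to E_8$. By \eqref{D4D4}, the centralizer $H$ of
$\theta$ in $E_8$ has dimension $28+12+96=136$, so $H=G\cdot SL_2$. The first factor
is a subsystem subgroup of $G$ of type $D_4$. All of these are conjugate \cite{Dy},
so we may take it to be $D$.

Lemma~\ref{vinberg} applies with $\fm=\Lie D$, and $N$ normalizes $D$. We get a
$G$-equivariant rational map from a representation of $G$ to
$H/N_H(D)=G/N_G(D)$. As in that lemma, every $G$-torsor therefore comes from
$L^+=N_G(D)$.

By \eqref{e7}, the identity component of $L^+$ is $L$. By \eqref{56}, $L^+$ acts on
the space $R$ of Lemma~\ref{sc.free} and permutes its three summands. An element that
preserves each summand induces an inner automorphism of $L$. It then belongs to $L$,
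because $L$ contains a maximal torus of $G$ and hence its own centralizer.

Let $\delta_i$ be the determinant of the quadratic form pulled back by $\varphi_i$.
It is a nonconstant $L$-invariant function that depends only on the $i$th summand.
Each nontrivial coset of $L$ in $L^+$ carries some $\delta_i$ to a function of a
different summand, so no element of that coset fixes a general vector. With
Lemma~\ref{sc.free}, this shows that $L^+$ acts generically freely on $R$. Hence
$\ed(G)\le48-37=11$.
\end{proof}

\end{document}
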